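\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\tw}{\mathrm{tw}}
\newcommand{\ptw}{\mathrm{ptw}}
\newcommand{\SUB}{\mathsf{SUB}}
\newcommand{\CI}{\mathsf{ColSub}}
\newcommand{\rise}{\operatorname{rise}}
\newcommand{\cost}{\operatorname{cost}}

\title{Bounded-Depth Complexity of Colorful Subgraph Detection\\ without Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhargav, Chen, Curticapean and Dwivedi determined the size of monotone arithmetic circuits of product-depth $\Delta$ for the colorful subgraph polynomial of a fixed graph $H$. The exponent is $\ptw_\Delta(H)+1$, where $\ptw_\Delta$ is a version of treewidth restricted to decompositions of height $\Delta$.

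We show that the same parameter, with the same $\Delta$, governs Boolean circuits \emph{with negations}. A circuit that detects colorful copies of $H$ and has at most $\Delta$ AND gates on each path needs size $n^{\Omega(\ptw_\Delta(H)/(\Delta^3\log^{3/2}(\tw(H)+1)))}$, whatever the fan-in of its gates.

For every fixed $k$, our method also shows that circuits of depth $2\Delta$ for distance-$k$ connectivity need size $n^{\Omega(k^{1/\Delta}/\Delta)}$. This matches the classical upper bound $n^{O(k^{1/\Delta})}$ up to the factor $\Delta$. The previous bound, due to Chen, Oliveira, Servedio and Tan (STOC 2016), was $n^{\Omega(k^{1/(2\Delta)}/\Delta)}$.
\end{abstract}

\section{Introduction}

Fix a pattern graph $H$. The host graph has $n$ vertices of each color $v\in V(H)$, and we look for a copy of $H$ in which every vertex has its own color. The algebraic and the Boolean form of this problem are
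\[
\CI_{H,n}=\sum_{f:V(H)\to[n]}\ \prod_{uv\in E(H)}x^{(uv)}_{f(u),f(v)},
\qquad
\SUB_{H,n}=\bigvee_{f:V(H)\to[n]}\ \bigwedge_{uv\in E(H)}x^{(uv)}_{f(u),f(v)} .
\]
Dynamic programming on a tree-decomposition evaluates both, and a central question is whether anything does much better. Marx~\cite{Mar10} gave evidence against this under the exponential-time hypothesis. Refutations of that hypothesis have since been announced (see the account in~\cite{Chu26}), which adds to the interest of unconditional bounds.

\paragraph{Monotone circuits.}
For monotone arithmetic computation the answer is known. Komarath, Pandey and Rahul~\cite{KPR23} proved that treewidth gives the exponent of the circuit size of $\CI_{H,n}$. Bhargav, Chen, Curticapean and Dwivedi~\cite{BCCD25} then treated circuits of product-depth $\Delta$. There the exponent is $\ptw_\Delta(H)+1$, where the \emph{pruned $\Delta$-treewidth} is the least width of a tree-decomposition of height at most $\Delta$ after the vertices of degree at most one are deleted. Komarath and Narayanan~\cite{KN26} obtained the analogue for formulas. These proofs read a decomposition of $H$ off a parse tree, and they depend on monotonicity.

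\paragraph{Circuits with negations.}
Extending Rossman's bound for cliques~\cite{Ros08}, Li, Razborov and Rossman~\cite{LRR17} proved that constant-depth Boolean circuits for $\SUB_{H,n}$ need size $n^{\Omega(\tw(H)/\log\tw(H))}$. Kush and Rossman~\cite{KR23} proved a bound for formulas whose exponent is roughly the cube root of the treedepth. Neither exponent grows when the depth is lowered. At a given depth both can be far from the truth: a path with $k$ edges has treewidth $1$ and treedepth about $\log k$, while its $\Delta$-treewidth is about $k^{1/\Delta}$.

\paragraph{Small-distance connectivity.}
Paths have received the most attention. \emph{Distance-$k$ connectivity} asks whether two given vertices of an $n$-vertex graph are joined by a path of length at most $k$. Recursive splitting gives circuits of depth $2\Delta$ and size $n^{O(k^{1/\Delta})}$. Lower bounds were proved by Ajtai~\cite{Ajt89}, by Beame, Impagliazzo and Pitassi~\cite{BIP98}, and by Rossman~\cite{Ros18}. The best tradeoff is that of Chen, Oliveira, Servedio and Tan~\cite{COST16}: depth $d$ requires size $n^{\Omega(k^{1/d}/d)}$, for $k$ up to $n^{1/5}$.

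This leaves a quadratic gap, $k^{1/d}$ against $k^{2/d}$, in the exponent. The issue is whether AND layers of unbounded fan-in can do the work of OR layers. On some inputs they can. If every vertex of a layered graph has at most one neighbor in each adjacent layer, then depth $\Delta+1$ suffices for size $n^{O(\Delta k^{1/\Delta})}$. For this special case Rossman~\cite{Ros24} proved a matching bound for monotone formulas, and the bound $n^{\Omega(\Delta k^{1/(2\Delta)})}$ for formulas with negations.

\paragraph{Our results: Bounded-depth circuits with negations.}
The Boolean counterpart of product-depth is \emph{AND-depth}, the largest number of AND gates on a path once all negations sit at the inputs. Gates have unbounded fan-in. Our main theorem says that pruned $\Delta$-treewidth controls this model as well. Throughout, $H$, $k$ and $\Delta$ are fixed and $n$ tends to infinity.

\begin{theorem}\label{thm:main}
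There is an absolute constant $\gamma>0$ with the following property. Let $H$ be a connected graph with at least three vertices and let $\Delta\ge1$. Then $\SUB_{H,n}$ has monotone circuits of AND-depth $\Delta$ and size $O(n^{\ptw_\Delta(H)+1}+n^2)$. For all large $n$, every circuit of AND-depth $\Delta$ that computes $\SUB_{H,n}$, monotone or not, has size at least
\[
n^{\gamma\,\ptw_\Delta(H)\,/\,\left(\Delta^3\log^{3/2}(\tw(H)+1)\right)} .
\]
\end{theorem}

The logarithm involves only the ordinary treewidth. So at each fixed AND-depth the exponent is determined up to a polylogarithmic factor for all patterns, and up to a constant factor on every class of bounded treewidth. For paths we get a better dependence on $\Delta$.

\begin{theorem}\label{thm:conn}
Let $k\ge4$, $\Delta\ge1$ and $r=\lfloor(k/2-1)^{1/\Delta}\rfloor$. Distance-$k$ connectivity has monotone circuits of depth $2\Delta$ and size $O(n^{\lceil k^{1/\Delta}\rceil+1})$. Every circuit of AND-depth $\Delta$ for this problem, and in particular every circuit of depth $2\Delta$, has size at least $n^{r/(4\Delta)-o(1)}$.
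\end{theorem}

Thus the exponent at a fixed even depth $d$ is $\Theta(k^{2/d})$. This closes the gap of~\cite{COST16} in the regime of fixed $k$.

Our results have three limits. They concern Boolean circuits, and say nothing about arithmetic circuits with cancellations. They do not cover patterns that grow with $n$, as~\cite{COST16} does. Finally, we do not know whether the logarithmic factor in Theorem~\ref{thm:main} can be removed. Rosenthal~\cite{Rsn19} showed that a loss of $\sqrt{\log\tw(H)}$ does occur for the random inputs of~\cite{LRR17}, which are close relatives of ours.

\paragraph{Our results: Depth hierarchy.}
The monotone hierarchy of~\cite{BCCD25} also has a counterpart with negations. A single additional AND layer, even in a monotone circuit, can lower the exponent from arbitrarily large to $2$.

\begin{theorem}\label{thm:dh}
For all $\Delta\ge1$ and $d\ge2$ there is a tree $H$ with at most $3d^\Delta$ vertices such that $\SUB_{H,n}$ has monotone circuits of AND-depth $\Delta+1$ and size $O(n^2)$, while every circuit of AND-depth $\Delta$ needs size $n^{\Omega(d/\Delta^3)}$.
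\end{theorem}

\paragraph{Techniques.}
As in~\cite{Ros08,LRR17}, we plant a solution in a sparse random input, and use the switching lemma to show that a fixed gate is rarely sensitive to a part of the solution that has a large boundary. We need this in a conditional form, as in Rossman's pathset method~\cite{Ros18}.

The new step is the treatment of AND gates. We add the planted solution piece by piece. At each moment we look at the \emph{first false input} of the gate, and add a minimal piece that makes this input true. The input is determined by what has already been added, so there is no union bound over the fan-in, and the probabilities of the successive steps multiply. An AND gate thus yields a chain of sets whose boundary can rise only a little \emph{in total}. An OR gate yields no chain at all. We obtain chains nested to depth $\Delta$, and these take the place of the parse trees of~\cite{BCCD25}.

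It remains to weight the pattern so that no cheap nested chains exist. For paths our weights imitate the skewed Sipser functions of~\cite{COST16}. For general patterns we build a hierarchy of well-linked sets, using the decomposition technique of Chekuri, Khanna and Shepherd~\cite{CKS05} and the rounding of vertex cuts by Feige, Hajiaghayi and Lee~\cite{FHL08}.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. Logarithms are to base $2$. Constants hidden in exponents are absolute, while other constants and $o(1)$ terms may depend on the pattern and on $\Delta$.

\subsection{Boolean circuits}

A \emph{circuit} has AND and OR gates of unbounded fan-in, and input gates labeled by literals or constants. Its \emph{size} is the number of gates, including input gates. It is \emph{monotone} if no literal is negated.

General negation gates can be pushed to the inputs by doubling the size. Wires between two gates of the same type can be bypassed without adding gates. Hence a circuit of depth $d$ may be assumed to have AND-depth at most $\lceil d/2\rceil$, and a circuit of AND-depth $\Delta$ may be assumed to have depth at most $2\Delta+1$.

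\begin{theorem}[\cite{LRR17}]\label{thm:lrr}
If $\tw(H)\ge2$, then circuits of any constant depth for $\SUB_{H,n}$ need size $n^{\Omega(\tw(H)/\log\tw(H))}$.
\end{theorem}

We use H{\aa}stad's switching lemma in the following standard form.

\begin{lemma}\label{lem:junta}
For all constants $d,a,\varepsilon>0$ there is a constant $J$ such that the following holds for large $m$. Take a circuit of depth $d$ and size at most $m^a$. Independently for each variable, leave it free with probability $m^{-\varepsilon}$, and otherwise set it to a uniform bit. With probability at least $1-m^{-a}$, every gate then depends on at most $J$ free variables.
\end{lemma}

\begin{proof}
Apply the restriction in $d$ rounds, each with rate $p=m^{-\varepsilon/d}$. In one round, a DNF or CNF of width $s$ becomes a decision tree of depth at most $s$, except with probability $(5ps)^s$~\cite{Has86}. Take $s$ a large constant, proceed layer by layer with a union bound over the gates, and put $J=2^s$.
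\end{proof}

\subsection{Graph theory}

The \emph{height} of a rooted tree is the largest number of nodes on a path from the root to a leaf.

\begin{definition}[\cite{BCCD25}]
The \emph{$\Delta$-treewidth} $\tw_\Delta(G)$ is the least width of a tree-decomposition of $G$ of height at most $\Delta$. Let $H^\dagger$ be the subgraph of $H$ induced by the vertices of degree at least two. The \emph{pruned $\Delta$-treewidth} is $\ptw_\Delta(H)=\tw_\Delta(H^\dagger)$.
\end{definition}

\begin{definition}
Let $0<\lambda\le1/10$. A nonempty set $Q\subseteq V(G)$ is \emph{$\lambda$-linked} in $G$ if every partition $V(G)=L\cup Z\cup R$ with no edge between $L$ and $R$ satisfies $|Z|\ge\lambda\min(|L\cap Q|,|R\cap Q|)$.
\end{definition}

If $Q$ is $\lambda$-linked and $|Z|\le\lambda|Q|/4$, then some component of $G-Z$ contains more than half of $Q$. We call it the \emph{main component}. Indeed, otherwise the components could be grouped into two sides, each with at least $|Q\setminus Z|/3>|Q|/4$ vertices of $Q$.

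The next theorem is the line-embedding form of the result of Arora, Rao and Vazirani, as used in~\cite{FHL08}, followed by a Lipschitz extension from $Q$ to $V$.

\begin{theorem}[\cite{ARV09}]\label{thm:arv}
Let $d$ be a nonnegative combination of cut semimetrics on a finite set $V$, and let $Q\subseteq V$. There is a map $f:V\to\mathbb R$ with $|f(u)-f(v)|\le d(u,v)$ for all $u,v$, such that
\[
\sum_{x,y\in Q}d(x,y)\le O\bigl(\sqrt{\log(|Q|+1)}\bigr)\sum_{x,y\in Q}|f(x)-f(y)| .
\]
\end{theorem}

\section{Nested chains in weighted graphs}\label{sec:chains}

This section introduces the quantity that we later extract from circuits, and bounds it from below. It involves no circuits.

\begin{definition}
An \emph{item graph} over $H$ is a graph $\Gamma$ with positive rational edge weights. Its vertices are called \emph{items}. Each item is \emph{placed} at a vertex $v$ of $H$ and \emph{assigned} to an edge of $H$ incident with $v$. Adjacent items must be placed at equal or adjacent vertices. The \emph{load} of $\Gamma$ is the maximum, over $v\in V(H)$, of the total weighted degree of the items placed at $v$.
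\end{definition}

For a set $F$ of items, let $\partial F$ be the total weight of the edges with exactly one end in $F$. For $F\subseteq F'$ put
\[
\rise(F,F')=\partial F'-\min\{\partial T: F\subseteq T\subseteq F'\}.
\]
This is nonnegative, and it is at least $\partial F'-\partial F$.

\begin{definition}
A pair $(F,F')$ with $F\subseteq F'$ is \emph{$(0,B)$-buildable} if all items of $F'\setminus F$ are assigned to the same edge of $H$. For $j\ge1$, it is \emph{$(j,B)$-buildable} if there is a chain $F=F_0\subset F_1\subset\dots\subset F_s=F'$ such that every step $(F_i,F_{i+1})$ is $(j-1,B)$-buildable and
\[
\sum_{i<s}\rise(F_i,F_{i+1})\le B .
\]
We write $\cost_\Delta(\Gamma)$ for the least $B$ such that $(\emptyset,V(\Gamma))$ is $(\Delta,B)$-buildable.
\end{definition}

\subsection{Paths}

With uniform weights, a path can be built from left to right with almost no rise. The next lemma uses weights that vary on $\Delta$ scales.

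\begin{lemma}\label{lem:path}
Let $H$ be a path with at least $2r^\Delta$ edges, where $r\ge1$. There is an item graph $\Gamma$ over $H$ with load at most $2\Delta$ and $\cost_\Delta(\Gamma)\ge r$.
\end{lemma}

\begin{proof}
Number the vertices of $H$ from $0$. For $1\le i\le 2r^\Delta$, place item $i$ at vertex $i$ and assign it to the edge $\{i-1,i\}$. For $1\le j\le\Delta+1$, cut the items into consecutive intervals of length $2r^{j-1}$, called \emph{$j$-intervals}. Join $i$ and $i+1$ by an edge whose weight is the number of $j\in[\Delta]$ for which they lie in the same $j$-interval. Omit edges of weight zero. The load is at most $2\Delta$.

Let $B<r$. We show by induction on $j\le\Delta$ that if $(F,F')$ is $(j,B)$-buildable, then $F'\setminus F$ contains no $(j+1)$-interval. The case $j=\Delta$ gives the lemma. For $j=0$, the set $F'\setminus F$ has at most one item.

Let $j\ge1$, take a chain $(F_i)$ for the pair, and suppose that $F'\setminus F$ contains a $(j+1)$-interval. Let $I$ be one of its $r$ constituent $j$-intervals. By induction, the first step that meets $I$ adds a nonempty proper subset $S_I$ of $I$. Suppose $S_I$ contains $e\in\{0,1,2\}$ of the two end items of $I$. Then it cuts at least $\max(1,e)$ edges inside $I$, each of weight at least $\Delta-j+1$. It is incident with at most $e$ edges that leave $I$, each of weight at most $\Delta-j$. The total weight of the former edges exceeds that of the latter by at least $1$.

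For a step $i$, let $T$ be $F_{i+1}$ minus the sets $S_I$ of the intervals first met in that step. Then $T$ contains $F_i$ and avoids these intervals. So $\partial F_{i+1}-\partial T$ is at least the number of these intervals. Summing over the steps gives total rise at least $r>B$, a contradiction.
\end{proof}

\subsection{Connection to $\Delta$-treewidth}

For the rest of this section, put
\[
G=H^\dagger,\qquad t=\tw(H)+1,\qquad A=\lfloor\ptw_\Delta(H)/\Delta\rfloor,\qquad \lambda=\frac1{10\log(10t)} .
\]

\begin{theorem}\label{thm:items}
If $A\ge10^4t$, then there is an item graph $\Gamma$ over $H$ with load $O(\Delta\log^{3/2}t)$ and $\cost_\Delta(\Gamma)\ge A/(1000\Delta)$.
\end{theorem}

Assume $A\ge10^4t$. The $j$-intervals will be replaced by blocks of varying width, and we need four lemmas to construct them.

Every nonempty connected set $C\subseteq V(G)$ is called \emph{$0$-hard}. For $j\ge1$, such a set is \emph{$j$-hard} if $\tw_j(G[C])\ge jA$.

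\begin{lemma}\label{lem:hard}
Let $j\ge1$ and $\tw_j(G[U])\ge jA$. If $X\subseteq U$ meets every $(j-1)$-hard subset of $U$, then $|X|>A$.
\end{lemma}

\begin{proof}
For $j=1$ we have $X=U$ and $|U|=\tw_1(G[U])+1>A$. For $j\ge2$, every component of $G[U\setminus X]$ has a decomposition of height at most $j-1$ with bags of size at most $(j-1)A$. Add $X$ to all these bags, and attach the decompositions to a new root with bag $X$. This gives $jA\le\tw_j(G[U])\le|X|+(j-1)A-1$.
\end{proof}

\begin{definition}
A \emph{$1$-block} is a pair $(\{v\},\{v\})$ with $v\in V(G)$. For $j\ge2$, a \emph{$j$-block} is a pair $(C,Q)$ with $Q\subseteq C\subseteq V(G)$ such that
\begin{enumerate}
\item $Q$ is $\lambda$-linked in $G[C]$ and $|Q|\le10t$, and
\item for every $Z\subseteq C$ with $|Z|\le\lambda|Q|/4$, the main component of $G[C]-Z$ contains a $(j-1)$-hard set.
\end{enumerate}
The vertices of $Q$ are the \emph{terminals} of the block.
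\end{definition}

\begin{lemma}\label{lem:pack}
Let $j\ge1$ and $U\subseteq V(G)$. Let $X^*$ be a smallest set that meets all $(j-1)$-hard subsets of $U$, and let $X\subseteq X^*$. Then $U$ contains vertex-disjoint $j$-blocks whose terminals lie in $X$ and number at least $|X|/3$ in total.
\end{lemma}

\begin{proof}
For $j=1$ take the vertices of $X$. For $j\ge2$ we delete a set $D$ from $G[U]$ in two phases.

First take a rooted tree-decomposition of $G[U]$ with bags of size at most $t$. As long as possible, choose a lowest node whose subtree covers at least $10t$ remaining vertices of $X$. Put its bag into $D$, and set aside all vertices covered by the subtree. This deletes at most $|X|/10$ vertices. Afterwards every component has fewer than $10t$ vertices of $X$.

Next, suppose that some component $C$ meets $X$, and that $C\cap X$ is not $\lambda$-linked in $G[C]$. Take a violating partition $L,Z,R$ and put $Z$ into $D$. Charge $\lambda$ to each vertex of $X$ on the side that has fewer of them, which pays for $Z$. Repeat as long as possible. Whenever a vertex is charged, the number of vertices of $X$ in its component at least halves. So this phase deletes at most $\lambda|X|\log(10t)=|X|/10$ vertices.

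Now $|D|\le|X|/5$, and each component $C$ that meets $X$ gives a pair $(C,C\cap X)$ satisfying condition~1. Call $C$ \emph{bad} if condition~2 fails for some set $Z_C$. Let $b$ be the number of vertices of $X$ in bad components, and let $M$ be the union of the main components of the graphs $G[C]-Z_C$ for bad $C$. None of these main components contains a $(j-1)$-hard set. Hard sets are connected, so every $(j-1)$-hard subset of $U$ that meets $M$ also meets $D\cup\bigcup_CZ_C$. In $X^*$ we may therefore replace $X^*\cap M$ by the latter set. By the minimality of $X^*$,
\[
b/2\le|X^*\cap M|\le|D|+\lambda b/4\le|X|/5+b/40 .
\]
So $b\le0.43|X|$, and the other components contain at least $(0.8-0.43)|X|\ge|X|/3$ vertices of $X$.
\end{proof}

\begin{lemma}\label{lem:flow}
Let $(C,Q)$ be a $j$-block with $j\ge2$, and let $X^*\subseteq C$ meet all $(j-2)$-hard subsets of $C$. Put $\kappa=\lceil A/|Q|\rceil$. There are a set $X\subseteq X^*$ with $|X|\ge A/4$ and, for each $x\in X$, a path $P_x$ in $G[C]$ from $Q$ to $x$, with the following properties. At most $\kappa$ of the paths start at any terminal, and at most $\lceil\kappa/\lambda\rceil$ of them use any vertex.
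\end{lemma}

\begin{proof}
Join a source to each terminal with capacity $\kappa$, and join each vertex of $X^*$ to a sink with capacity $1$. Give the vertices of $C$ capacity $\lceil\kappa/\lambda\rceil$ and the edges infinite capacity. By the integral max-flow min-cut theorem, it suffices to exclude a cut of capacity less than $A/4$.

Such a cut has fewer than $|Q|/4$ source arcs, fewer than $A/4$ sink arcs, and a vertex set $Z$ with $|Z|<\lambda|Q|/4$. The main component of $G[C]-Z$ contains more than $|Q|/2$ terminals. It also contains a $(j-1)$-hard set, and hence more than $A$ vertices of $X^*$ by Lemma~\ref{lem:hard}. So it connects the source to the sink, a contradiction.
\end{proof}

\begin{lemma}\label{lem:weights}
Let $Q$ be $\lambda$-linked in a graph $K$. There are nonnegative rational weights on $E(K)$, with all weighted degrees $O(\sqrt{\log(|Q|+1)}/\lambda)$, such that every $S\subseteq V(K)$ cuts weight at least $\min(|S\cap Q|,|Q\setminus S|)$.
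\end{lemma}

\begin{proof}
Put $q=|Q|$, and suppose that no such weights have all weighted degrees at most $\eta$. By linear programming duality there are numbers $\mu_S\ge0$ and $s_v\ge0$ as follows. Let $d(u,v)$ be the sum of $\mu_S$ over the sets $S$ that separate $u$ from $v$. Then $d(u,v)\le s_u+s_v$ for every edge $uv$, and
\[
\eta\sum_vs_v<\sum_S\mu_S\min(|S\cap Q|,|Q\setminus S|)\le\frac1q\sum_{x,y\in Q}d(x,y).
\]
Take $f$ from Theorem~\ref{thm:arv}. For real $\tau$, the set $Z_\tau=\{v:|f(v)-\tau|\le s_v\}$ contains an end of every edge between $\{f\le\tau\}$ and $\{f>\tau\}$. So one of these two sets contains at most $|Z_\tau|+|Z_\tau|/\lambda\le2|Z_\tau|/\lambda$ vertices of $Q$. Therefore
\[
\sum_{x,y\in Q}|f(x)-f(y)|\le\int2q\cdot\frac{2|Z_\tau|}\lambda\,d\tau=\frac{8q}\lambda\sum_vs_v .
\]
Together these inequalities give $\eta=O(\sqrt{\log(q+1)}/\lambda)$. For a larger rational $\eta$ the linear program is feasible, and so it has a rational solution.
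\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:items}]
\emph{The blocks.} We build a tree of blocks. Its root is a formal node of level $\Delta+1$. Take a smallest set meeting all $(\Delta-1)$-hard subsets of $V(G)$. It has more than $A$ vertices by Lemma~\ref{lem:hard}. Lemma~\ref{lem:pack}, applied to this whole set, gives disjoint $\Delta$-blocks. These are the children of the root.

Now let $g=(C_g,Q_g)$ be a $j$-block of the tree with $j\ge2$. Take a smallest set $X^*$ meeting all $(j-2)$-hard subsets of $C_g$. Lemma~\ref{lem:flow} gives a set $X\subseteq X^*$ and paths $P_x$. Lemma~\ref{lem:pack} then gives disjoint $(j-1)$-blocks inside $C_g$ with terminals in $X$. These are the children of $g$.

For a node $g$ of level at least $2$, let $R_g$ be the union of the terminal sets of its children. Then $|R_g|\ge A/12$. Blocks of the same level are vertex-disjoint.

\emph{The item graph.} A $j$-block $g$ has an item $(j,v)$ for each $v\in C_g$. A $1$-block on the vertex $v$ has a second item $(0,v)$, joined to $(1,v)$ by an edge of weight $1$. The root has no items. We place $(j,v)$ at $v$. Every $v\in V(G)$ has two distinct incident edges in $H$. We assign $(0,v)$ to one of them, and all other items at $v$ to the second.

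For a $j$-block $g$ with $j\ge2$, we add up the following two weightings.
\begin{enumerate}
\item On the copy of $G[C_g]$ formed by the items of $g$, put $24$ times the weights that Lemma~\ref{lem:weights} gives for $Q_g$.
\item For each $x\in R_g$, extend the copy of $P_x$ by a \emph{vertical} edge from $(j,x)$ to $(j-1,x)$. Put weight $|Q_g|/|R_g|$ on every edge of the extended path.
\end{enumerate}
We have $\kappa\le2A/|Q_g|$ and $|R_g|\ge A/12$. So the paths starting at one terminal have total weight at most $24$, and those through one item have total weight $O(1/\lambda)$. Each vertical edge has weight at most $1$. Hence every item has weighted degree $O(\log^{3/2}t)$. At most $\Delta+1$ items are placed at a vertex, which gives the bound on the load.

\emph{Measuring progress.} Let $F$ be a set of items. For a $j$-block $g$, let $\sigma_g(F)$ be the fraction of $v\in Q_g$ with $(j,v)\in F$. For a node $g$ of level $j\ge2$, let
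\[
\phi_g(F)=\sum_{h\text{ child of }g}\frac{|Q_h|}{|R_g|}\,\sigma_h(F),
\]
which is the fraction of $x\in R_g$ with $(j-1,x)\in F$. For a $1$-block, let $\phi_g(F)$ be the fraction of its two items that lie in $F$. Both quantities are nondecreasing in $F$.

Let $I_g$ consist of the items of $g$ and of its descendants. Let $\partial_gF$ be the weight of the edges inside $I_g$ that $F$ cuts. For every block $g$ and every $F$ there is $s\in\{0,1\}$ with
\begin{equation}\label{eq:side}
|Q_g|\cdot\max\bigl(|\sigma_g(F)-s|,\ |\phi_g(F)-s|\bigr)\le\partial_gF .
\end{equation}
For a $1$-block, take $s=\sigma_g(F)$. Otherwise let $s$ be the majority value of the indicator of $F$ on the terminal items of $g$, and let $b=|Q_g|\,|\sigma_g(F)-s|$ be the number of terminal items that disagree with $s$. The first weighting contributes at least $24b$ to $\partial_gF$. The extended paths whose last item disagrees with $s$ have total weight $|Q_g|\,|\phi_g(F)-s|$. Each of them either contains a cut edge or starts at a disagreeing terminal, and those of the second kind have total weight at most $24b$. This proves~\eqref{eq:side}.

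\begin{claim}
Put $B=A/(1000\Delta)$ and let $0\le j\le\Delta$. If $(F,F')$ is $(j,B)$-buildable and $\partial F\le(\Delta-j)B$, then $\phi_g(F')-\phi_g(F)\le1/2$ for every node $g$ of level $j+1$.
\end{claim}

For $j=0$ this holds because the two items of a $1$-block are assigned to different edges. Let $j\ge1$ and take a chain $(F_i)$ for the pair. Every $F_i$ has $\partial F_i\le\partial F+B$, so the induction hypothesis applies to every step.

For a child $h$ of $g$, put $M_h=\max_i\partial_hF_i$. Suppose that $M_h<|Q_h|/10$. By~\eqref{eq:side}, for each $i$ both $\sigma_h(F_i)$ and $\phi_h(F_i)$ are within $1/10$ of some $s_i\in\{0,1\}$. One step changes $\phi_h$ by at most $1/2$, so $s_i$ does not depend on $i$. Thus $\sigma_h$ grows by at most $1/10$ along the whole chain. The other children have $|Q_h|\le10M_h$, and so
\begin{equation}\label{eq:progress}
\phi_g(F')-\phi_g(F)\le\frac1{10}+\frac{10}{|R_g|}\sum_hM_h .
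\end{equation}

To bound the sum, fix a step $i$. Let $S_i$ be the part of $F_{i+1}\setminus F_i$ that lies in the sets $I_h$ with $\partial_hF_{i+1}>\partial_hF_i$. The only edges leaving $I_h$ are vertical edges of $g$. Let $u_i$ be the weight of the vertical edges of $g$ that end in $S_i$. Taking $T=F_{i+1}\setminus S_i$ in the definition of the rise gives
\[
\rise(F_i,F_{i+1})\ge\sum_h\max(0,\ \partial_hF_{i+1}-\partial_hF_i)-u_i .
\]
The sets $S_i$ are disjoint. The vertical edges of a block $g$ have total weight $|Q_g|\le10t$, and the root has none. So $\sum_iu_i\le10t$, and summing over $i$ yields
\[
\sum_hM_h\le\partial F+B+10t\le\Delta B+10t\le A/500 .
\]
Since $|R_g|\ge A/12$, the right side of~\eqref{eq:progress} is at most $0.34$. This proves the claim.

For the root $g$ we have $\phi_g(\emptyset)=0$ and $\phi_g(V(\Gamma))=1$. By the claim with $j=\Delta$, the pair $(\emptyset,V(\Gamma))$ is not $(\Delta,B)$-buildable.
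\end{proof}

\section{Upper bounds in Theorem~\ref{thm:main} and Theorem~\ref{thm:conn}}

The upper bounds are known, and we recall them briefly. For Theorem~\ref{thm:main}, we read the construction of~\cite{BCCD25} over the Boolean semiring.

Take an optimal decomposition of $H^\dagger$ of height at most $\Delta$. Give each edge of $H^\dagger$ to a bag that contains it, and each vertex of degree one to a bag that contains its neighbor. For each bag and each map from that bag to $[n]$, create an AND gate with three kinds of inputs:
\begin{itemize}
\item the variables of the edges given to the bag;
\item for each vertex of degree one given to the bag, the OR of the $n$ relevant variables of its edge;
\item for each child bag, the OR of the gates of all compatible maps.
\end{itemize}
The output is the OR of the gates of the root bag. This circuit has AND-depth at most $\Delta$ and size $O(n^{\ptw_\Delta(H)+1}+n^2)$.

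For Theorem~\ref{thm:conn}, put $q=\lceil k^{1/\Delta}\rceil$. Write a distance bound $l\le q^j$ as a sum of at most $q$ bounds that are each at most $q^{j-1}$. Then ``$u$ and $v$ have distance at most $l$'' is an OR, over at most $n^{q-1}$ choices of intermediate vertices, of an AND of statements with the smaller bounds. After $\Delta$ levels only single edges and equalities remain. The circuit has depth at most $2\Delta$ and size $O(n^{q+1})$.

\section{Lower bounds in Theorem~\ref{thm:main} and Theorem~\ref{thm:conn}}

Both lower bounds follow from Section~\ref{sec:chains} and the next theorem.

\begin{theorem}\label{thm:lb}
Let $\Gamma$ be an item graph over $H$ with load $\ell>0$. Every circuit of AND-depth $\Delta$ for $\SUB_{H,n}$ has size at least $n^{\cost_\Delta(\Gamma)/(2\ell)-o(1)}$.
\end{theorem}

Scaling the weights does not change the ratio of cost to load, so we assume that the weights $c(e)$ are integers. Put $m=\lfloor n^{1/\ell}\rfloor$, $V=V(\Gamma)$ and $E=E(\Gamma)$. For $F\subseteq V$, let $E(F)$ be the set of edges with an end in $F$, and let $\beta(F)$ be half the sum of the weighted degrees of the items in $F$. Then
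\begin{equation}\label{eq:beta}
c(E(F))=\beta(F)+\tfrac12\partial F .
\end{equation}

A \emph{labeling} $\alpha$ gives each edge $e\in E$ a label in $[m^{c(e)}]$. Write $\alpha_x$ for its restriction to the edges at the item $x$. We introduce a variable $y_{x,a}$ for each item $x$ and each labeling $a$ of the edges at $x$, and consider the function
\[
f(y)=\bigvee_\alpha\ \bigwedge_{x\in V}y_{x,\alpha_x}.
\]

This function is obtained from $\SUB_{H,n}$ by a substitution. Identify host vertices of color $v$ with the labelings of the edges incident with the items placed at $v$. There are at most $m^\ell\le n$ such labelings, and the remaining host vertices are left isolated. Consider the variable for a pair of such labelings along an edge $uv$ of $H$. If the two labelings disagree, replace it by $0$. Otherwise replace it by the conjunction of the variables $y_{x,a}$, where $x$ ranges over the items assigned to $uv$ and $a$ is read off the labelings. Colorful copies of $H$ then correspond exactly to the satisfied terms of $f$.

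Fix $B<\cost_\Delta(\Gamma)$ and $0<\delta<1$. We derive a contradiction from a circuit for $\SUB_{H,n}$ of AND-depth $\Delta$ and size at most $m^{B/2-2\delta}$, for large $n$. This will prove Theorem~\ref{thm:lb}.

We may assume that the circuit has depth at most $2\Delta+1$. We may also assume that all paths from a given gate to the inputs contain the same number of AND gates, called the \emph{level} of the gate, and that the output has level $\Delta$. For this it suffices to insert AND gates of fan-in one, which multiplies the size by at most $\Delta+1$. From now on, ``gate'' means a gate of this circuit, viewed as a function of $y$. After the substitution, all these functions are computed in one circuit of depth at most $2\Delta+2$ and size polynomial in $m$.

\subsection{Jumps of gates}

Put $\varepsilon=\delta/(2|V|^2)$, $\theta=m^{-\varepsilon}$ and $p_x=2^{-|V|-2}m^{-\beta(\{x\})}$. We restrict the variables at random in two stages. First, each $y_{x,a}$ independently becomes a \emph{candidate} with probability $2p_x$, and all other variables are set to $0$. Second, each candidate is left free with probability $\theta$, and is otherwise set to a uniform bit.

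Let $Y$ be the set of variables that are set to $1$. It contains each $y_{x,a}$ independently with probability at most $p_x$. Given $Y$, each $y_{x,a}\notin Y$ is free, independently, with some probability $q_x\ge p_x\theta$.

Apply Lemma~\ref{lem:junta} to the second stage, with a constant $a_0\ge2c(E)+2$ in the role of $a$, large enough to bound the size. Let $J$ be the resulting constant. Call $Y$ \emph{good} if, conditioned on $Y$, every gate depends on at most $J$ free variables except with probability $m^{1-a_0}$. By Markov's inequality, $Y$ is good with probability at least $1-1/m$.

Let $\alpha$ be a uniformly random labeling, independent of $Y$. For $F\subseteq V$, let $Y+\alpha_F$ be the input whose true variables are those of $Y$ together with $y_{x,\alpha_x}$ for $x\in F$. Given $Y$, it depends only on the labels of $E(F)$.

\begin{definition}
Given $Y$ and $\alpha$, a pair $(F,F')$ with $F\subsetneq F'$ is a \emph{jump} of a gate $g$ if $g(Y+\alpha_{F'})=1$, and $g(Y+\alpha_T)=0$ for all $T$ with $F\subseteq T\subsetneq F'$.
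\end{definition}

\begin{lemma}\label{lem:output}
With probability at least $3/4$, the pair $(\emptyset,V)$ is a jump of the output gate.
\end{lemma}

\begin{proof}
Clearly $f(Y+\alpha_V)=1$. Suppose that $f(Y+\alpha_T)=1$ for some $T\ne V$, witnessed by a labeling $\alpha'$. Put $U=\{x\in T:\alpha'_x=\alpha_x\}$. Then $U\ne V$, the labelings $\alpha'$ and $\alpha$ agree on $E(U)$, and $y_{x,\alpha'_x}\in Y$ for all $x\notin U$. For fixed $\alpha$ and $U$, the expected number of labelings $\alpha'$ with the last two properties is at most
\[
m^{c(E\setminus E(U))}\cdot2^{-|V|-2}\,m^{-\beta(V\setminus U)}\le2^{-|V|-2},
\]
since both ends of every edge of $E\setminus E(U)$ lie outside $U$. Now sum over $U$.
\end{proof}

\begin{lemma}\label{lem:rare}
Fix a good $Y$, a gate $g$, sets $F\subsetneq F'$, and the labels of $E(F)$. Over the remaining labels, the probability that $(F,F')$ is a jump of $g$ is at most $m^{-\rise(F,F')/2+\delta/|V|}$.
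\end{lemma}

\begin{proof}
Choose $T$ with $F\subseteq T\subseteq F'$ and $\rise(F,F')=\partial F'-\partial T$. We may assume $T\ne F'$, since otherwise the rise is zero. Fix the labels of $E(T)$ arbitrarily, consistently with those of $E(F)$. Call a labeling of $E(F')\setminus E(T)$ \emph{critical} if it makes $(F,F')$ a jump of $g$, and let $N$ be the number of critical labelings.

A critical labeling determines one variable $y_{x,\alpha_x}$ for each $x\in F'\setminus T$, and it is determined by these variables. None of them lies in $Y$, because removing any one of them from $Y+\alpha_{F'}$ changes the value of $g$.

Now draw the free variables, conditioned on $Y$. Let $\mathcal E$ be the event that $y_{x,\alpha_x}$ is free or lies in $Y$ for every $x\in T$. For large $m$,
\[
\Pr[\mathcal E]\ge\prod_{x\in V}p_x\theta\ge m^{-c(E)-1}.
\]
Let $N'$ count the critical labelings all of whose variables are free. These variables belong to items outside $T$, so
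\[
\mathbb E[N'\mid\mathcal E]=N\prod_{x\in F'\setminus T}q_x .
\]

Suppose that $\mathcal E$ holds and that a critical labeling is counted by $N'$. Then $Y+\alpha_{F'}$ is consistent with the restriction, and so the restricted gate $g$ depends on each variable of that labeling. Hence $N'\le J^{|V|}$ whenever $\mathcal E$ holds and $g$ depends on at most $J$ free variables. We always have $N'\le m^{c(E)}$. Since $Y$ is good,
\[
\mathbb E[N'\mid\mathcal E]\le J^{|V|}+m^{c(E)}\cdot m^{1-a_0}\cdot m^{c(E)+1}\le J^{|V|}+1 .
\]
For large $m$ it follows that $N\le m^{\beta(F'\setminus T)+2\varepsilon|V|}$.

By~\eqref{eq:beta}, the set $E(F')\setminus E(T)$ has $m^{\beta(F'\setminus T)+(\partial F'-\partial T)/2}$ labelings. Dividing, and using $2\varepsilon|V|=\delta/|V|$, gives the stated bound for every choice of labels on $E(T)$. Average over these choices.
\end{proof}

\subsection{Nested chains from circuits}

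Order the inputs of every AND gate. Given $Y$ and $\alpha$, we say that an AND gate $g$ \emph{follows} a chain $F_0\subsetneq\dots\subsetneq F_s$ if the following holds for each $i<s$: the gate $g$ is false on $Y+\alpha_{F_i}$, and $(F_i,F_{i+1})$ is a jump of the first input of $g$ that is false on $Y+\alpha_{F_i}$.

\begin{lemma}\label{lem:chain}
Fix a good $Y$. With probability $1-o(1)$ over $\alpha$, no AND gate follows a chain whose total rise exceeds $B$.
\end{lemma}

\begin{proof}
Fix a gate and a chain. Reveal the labels of $E(F_0),E(F_1),\dots$ in this order. The labels of $E(F_i)$ decide the conditions for all steps before step $i$. They also decide which input of the gate, if any, is the first to be false on $Y+\alpha_{F_i}$.

So Lemma~\ref{lem:rare}, applied to this one input, bounds the conditional probability of the condition for step $i$ by $m^{-\rise(F_i,F_{i+1})/2+\delta/|V|}$. A chain has at most $|V|$ steps. If its total rise exceeds $B$, the gate therefore follows it with probability at most $m^{-B/2+\delta}$. There are $O(m^{B/2-2\delta})$ gates and a constant number of chains.
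\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
For large $m$, we can fix $Y$ and $\alpha$ so that the conclusions of Lemmas~\ref{lem:output} and~\ref{lem:chain} both hold. We show by induction along the circuit that every jump $(F,F')$ of a gate $g$ of level $j$ is $(j,B)$-buildable.

\emph{Input gates.} A constant has no jumps. Neither does a negated literal, since it is a nonincreasing function of $y$. A positive literal is a constant or a conjunction of variables whose items are all assigned to one edge of $H$. Every item of $F'\setminus F$ must occur in this conjunction, so the jump is $(0,B)$-buildable.

\emph{OR gates.} Some input of $g$ is true on $Y+\alpha_{F'}$. This input is false wherever $g$ is false. So $(F,F')$ is a jump of this input, which also has level $j$.

\emph{AND gates.} Start with $F_0=F$. As long as $F_i\ne F'$, the gate $g$ is false on $Y+\alpha_{F_i}$. Let $h_i$ be its first false input. Since $g$ is true on $Y+\alpha_{F'}$, so is $h_i$. Choose $F_{i+1}$ inclusion-minimal such that $F_i\subseteq F_{i+1}\subseteq F'$ and $h_i$ is true on $Y+\alpha_{F_{i+1}}$. Then $(F_i,F_{i+1})$ is a jump of $h_i$, and so it is $(j-1,B)$-buildable. The process ends at $F'$, and $g$ follows the resulting chain. Its total rise is therefore at most $B$, and $(F,F')$ is $(j,B)$-buildable.

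At the output gate we find that $(\emptyset,V)$ is $(\Delta,B)$-buildable. This contradicts $B<\cost_\Delta(\Gamma)$.
\end{proof}

\subsection{Lower bounds for $\SUB_{H,n}$ and connectivity}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Put $t=\tw(H)+1$ and $A=\lfloor\ptw_\Delta(H)/\Delta\rfloor$. If $A\ge10^4t$, then Theorems~\ref{thm:items} and~\ref{thm:lb} give the exponent
\[
\frac{A/(1000\Delta)}{O(\Delta\log^{3/2}t)}-o(1)=\Omega\!\left(\frac{\ptw_\Delta(H)}{\Delta^3\log^{3/2}t}\right).
\]
Otherwise $\ptw_\Delta(H)=O(\Delta t)$, and an exponent of $\Omega(t/\log t)$ suffices. For $\tw(H)\ge2$ this is Theorem~\ref{thm:lrr}. For $\tw(H)=1$ it holds because the function depends on at least $n^2$ variables.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:conn}]
Let $H$ be the path with $k-2$ edges, and note that $k-2\ge2r^\Delta$. Given a host graph for $\SUB_{H,n'}$, add one new vertex adjacent to all vertices of the first color, and another adjacent to all vertices of the last color. The new vertices have distance at most $k$ exactly if the host graph contains a colorful copy of $H$.

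So a circuit for distance-$k$ connectivity on $n$ vertices computes $\SUB_{H,n'}$ for $n'=\lfloor(n-2)/(k-1)\rfloor$, once some of its inputs are fixed. Lemma~\ref{lem:path} and Theorem~\ref{thm:lb} give the size bound $n^{r/(4\Delta)-o(1)}$.
\end{proof}

\section{Depth hierarchy}

The hierarchy theorem follows by applying Theorem~\ref{thm:main} to the trees studied in~\cite{BCCD25}.

\begin{proof}[Proof of Theorem~\ref{thm:dh}]
Let $T$ be the full $d$-ary tree of height $\Delta+1$. Obtain $H$ by attaching one new vertex to each leaf of $T$. Then $H$ has at most $3d^\Delta$ vertices, and $H^\dagger=T$. It is shown in~\cite[Section~3.2]{BCCD25} that $\tw_{\Delta+1}(T)=1$ and $\tw_\Delta(T)\ge d-1$. By Theorem~\ref{thm:main}, the function $\SUB_{H,n}$ has monotone circuits of size $O(n^2)$ at AND-depth $\Delta+1$. Since $\tw(H)=1$, the same theorem gives the lower bound $n^{\gamma(d-1)/\Delta^3}$ at AND-depth $\Delta$.
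\end{proof}

Among trees of this size, the separation is optimal up to a factor polynomial in $\Delta$ in the exponent. In any tree, deleting $O(d)$ vertices shrinks all components by a factor of $d$. So every tree with $O(d^\Delta)$ vertices has $\Delta$-treewidth $O(\Delta d)$.

\end{document}
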